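\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}

\newcommand{\poly}{\mathsf{poly}}
\newcommand{\fp}{\mathsf{fp}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\Hi}{\mathsf{Hi}}
\newcommand{\Left}{\mathsf{Left}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sub}[1]{2^{O(\sqrt{\log #1\log\log #1})}}

\title{Edit Distance: Sketches of Nearly Optimal Size for Every Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two parties holding $x,y\in\{0,1\}^n$ can separately compute sketches of $k^{1+o(1)}\log n+O(k\log n\log\log n)$ bits, from which a referee recovers the edit distance and an optimal list of edits if the distance is at most $k$, and reports ``error'' otherwise. Here $k^{o(1)}$ stands for $\sub{k}$ and does not depend on $n$. The first such sketch, by Belazzougui and Zhang, has $O(k^8\log^5 n)$ bits. The best bounds so far were $O(k^2\log^3 n)$ and $k\,\sub{n}$, and $\Omega(k\log(n/k))$ bits are necessary. We also show that if only the distance is wanted, then $k^{1+o(1)}$ bits suffice, however long the strings are. Encoding and decoding take polynomial time.
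\end{abstract}

\section{Introduction}

The \emph{edit distance} $ed(x,y)$ is the least number of insertions, deletions and substitutions that turn $x$ into $y$. We consider the sketching problem of Belazzougui and Zhang~\cite{BZ16}. Alice holds $x\in\{0,1\}^n$, Bob holds $y\in\{0,1\}^n$, and each sends one message, called a sketch, to a referee who sees neither string. All three share random bits and know a threshold $k$. If $ed(x,y)>k$, the referee must report ``error''. Otherwise we ask for one of two outputs.
\begin{itemize}
\item \emph{Script.} An optimal list of edits, with their positions and characters. This is the problem solved in~\cite{BZ16}.
\item \emph{Distance.} Only the number $ed(x,y)$.
\end{itemize}

\paragraph{Motivations.}
A string that has been sketched once can be compared with any other sketched string, for instance in a similarity join. In such uses $k$ is far smaller than $n$. The script needs $\Omega(k\log(n/k))$ bits, since for $x=0^n$ it determines any $y$ with $k$ ones. The distance needs $\Omega(k)$ bits~\cite{JNW21}. Every known sketch exceeds these bounds either by a second factor of $k$ or by a factor that grows faster than any power of $\log n$. We show that neither loss is needed.

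\paragraph{Our Results.}
Table~\ref{tab:results} compares our bounds with earlier ones.
\begin{enumerate}
\item We sketch the script in $k\,\sub{k}\log n+O(k\log n\log\log n)$ bits (Theorem~\ref{thm:script}). This is smaller than all previous bounds whenever $k=n^{o(1)}$. For $k=n^{\Omega(1)}$ it has the same form as the bound of Kouck\'y and Saks~\cite{KS24}. The second term is absorbed by the first once $k\ge\log n$.
\item We sketch the distance in $k\,\sub{k}$ bits (Theorem~\ref{thm:distance}). To our knowledge, this is the first sketch for exact edit distance whose size does not depend on $n$.
\end{enumerate}
As in~\cite{BZ16}, the alphabet is binary and the success probability is $0.9$. The sketch of~\cite{KS24} allows larger alphabets and has error $1/n$. A majority vote over $O(\log n)$ copies gives us that error too, and our bound is then still smaller for $k=n^{o(1)}$. We do not reach the lower bounds exactly; Section~\ref{sec:conclusion} discusses what remains.

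\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
output & sketch size (bits) & ref.\\
\hline
script & $O(k^8\log^5 n)$ & \cite{BZ16}\\
 & $O(k^3\log^3 n)$ & \cite{JNW21}\\
 & $O(k^2\log^3 n)$ & \cite{KPS21}\\
 & $k^2\,\poly(\log n)$ & \cite{BK23}\\
 & $k\,\sub{n}$ & \cite{KS24}\\
 & $k\,\sub{k}\log n+O(k\log n\log\log n)$ & \bf new\\
\hline
distance & $k\,\sub{k}$ & \bf new\\
\hline
\end{tabular}
\caption{Sketches for edit distance with threshold $k$ on strings of length $n$.}
\label{tab:results}
\end{table}

\paragraph{Related Work.}
We mention the work on which we build.

\smallskip\noindent\emph{Sketching.}
The sketches in~\cite{BZ16,JNW21,KPS21} use the random walk of Chakraborty, Goldenberg and Kouck\'y~\cite{CGK16}. Bhattacharya and Kouck\'y~\cite{BK23} instead cut the strings at randomly marked places of a locally consistent parse, and describe each piece by a small grammar. The closest work to ours is~\cite{KS24}. It applies these cuts recursively, and it tags each grammar with a hash value that changes when the piece has many edits, so that such pieces are revealed in full. We follow that architecture. From it we also take the use of a canonical alignment and of bounded capacities to contain the effect of a bad cut. Locating edits through a tree of lengths goes back to~\cite{BZ16}.

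\smallskip\noindent\emph{Embeddings.}
The hash in~\cite{KS24} comes from the $\ell_1$ embedding of Ostrovsky and Rabani~\cite{OR07}, whose distortion is $\sub{n}$. A recent preprint~\cite{OAI26} shows that this distortion is optimal up to the constant in the exponent. Known length reductions for general strings have distortion that grows with the reduction factor~\cite{BES06,CGKK18}. Deleting periods from a long common periodic stretch is a familiar way to shorten a pair of strings; see~\cite{BZ16,DGHKS23}.

\smallskip\noindent\emph{Document Exchange.}
If the receiver holds $y$, then $O(k\log(n/k))$ bits suffice~\cite{Hae19}. Our referee holds neither string.

\paragraph{Techniques Overview.}
The length $n$ enters the bound of~\cite{KS24} in three ways, and we treat them in turn.

\smallskip\noindent\emph{The depth of the parse.}
We use the random walk only to choose cuts. After this, each block that contains an edit is periodic outside $\poly(k)$ positions. Such a block may be very long, but its parse has depth $O(\log k)$.

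\smallskip\noindent\emph{The embedding.}
We shorten a block to length $\poly(k)$ before embedding it. The difficulty is that a single edit inside a long periodic stretch creates a defect that only one party sees, so the parties cannot agree on what to delete. We place the defects in $\poly(k)$ ordered slots, using a random search tree in which each defect is weighted by the cost of repairing it. One edit then moves defects of total weight $O(\log k)$ in expectation. Hence we pay the distortion of~\cite{OR07} only at length $\poly(k)$.

\smallskip\noindent\emph{The positions.}
Inside a block we read positions from its shallow parse. For the blocks themselves, we round all lengths in a binary tree so that both parties obtain the same rounded prefix sums. Only $O(\log k+\log\log n)$ bits per level are then missing.

\paragraph{Notations.}
The \emph{boundaries} of a string $X$ are $0,\dots,|X|$, where boundary $a$ follows the $a$-th character. An \emph{alignment} of $X$ and $Y$ is a monotone path of pairs of boundaries from $(0,0)$ to $(|X|,|Y|)$, whose steps are matches and edits. The \emph{canonical} alignment is the optimal one whose sequence of steps is lexicographically first, and the \emph{script} is the list of its edits. Any point of the canonical alignment splits it into two canonical alignments. Cuts of $X$ and $Y$ are \emph{compatible} if they are equal in number and the canonical alignment passes through each pair of corresponding cuts. In that case the script of $(X,Y)$ is the concatenation of the shifted scripts of the pieces.

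\section{Preliminaries}

We set $K=c_0k^2$ for a sufficiently large constant $c_0$, and $\delta=K^{-10}$. We assume that $n$ exceeds a large constant. Our algorithms use random functions and random reals. They inspect only polynomially many bits of these, so polynomially many public bits suffice. We write $\fp$ for a random function from strings to $O(\log n)$ bits, and condition throughout on its being injective on the substrings of $x$ and $y$.

\paragraph{The CGK Embedding.}
Pad $x$ with zeros and start a pointer at $i_1=1$. For $t=1,\dots,3n$, set $x'[t]=x[i_t]$ and $i_{t+1}=i_t+r_t(x[i_t])$, where the $r_t:\{0,1\}\to\{0,1\}$ are independent random functions. Define $y'$ with the same $r_t$. We write $ham$ for Hamming distance.

\begin{lemma}[\cite{CGK16}]\label{lem:cgk}
There is a constant $c_1$ such that, with probability at least $0.999$, both pointers pass position $n$ and $ed(x,y)/2\le ham(x',y')\le c_1\,ed(x,y)^2$.
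\end{lemma}

\paragraph{The OR Embedding.}
We apply the following only to strings of length $\poly(K)$.

\begin{lemma}[\cite{OR07}]\label{lem:or}
There is a random polynomial-time map $\varphi:\{0,1\}^\ell\to\ell_1$ such that each pair $U,V$ satisfies $ed(U,V)\le\|\varphi(U)-\varphi(V)\|_1\le\sub{\ell}\,ed(U,V)$ with probability at least $1-1/\ell$.
\end{lemma}

\paragraph{Periods.}
We set $P=c_1K^2+K$, $A=P^3$ and $G=100KP$.

\begin{definition}[{\bf Break and Tame String}]
A position $i\le|X|-2P$ is a \emph{break} of $X$ if $X[i..i+2P]$ has no period at most $P$. A string is \emph{tame} if it has at most $A$ breaks.
\end{definition}

Substrings of tame strings are tame. By the periodicity lemma~\cite{FW65}, if two strings with periods at most $P$ share $2P$ consecutive characters, then they extend those characters to the same infinite periodic word. In particular, a string of length more than $2P$ with no break has a period at most $P$. We use these facts freely.

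\paragraph{Set Differences.}
The next lemma is a standard use of invertible lookup tables~\cite{GM11}. Its proof is in Appendix~\ref{app:table}. By the \emph{differing cells} of two arrays we mean their indices together with both contents.

\begin{lemma}\label{lem:table}
Let $N\le\poly(K)$ and $\ell\ge\log K$. There is a random map from sets of $\ell$-bit items to tables of $2rN$ cells of $O(\ell)$ bits, where $r=O(\log K)$, with the following properties. The tables of $Z$ and $Z'$ differ in at most $r|Z\triangle Z'|$ cells. If $|Z\triangle Z'|\le N$, then with probability $1-\delta$ the sets $Z\setminus Z'$ and $Z'\setminus Z$ can be computed from the differing cells. We call $N$ the \emph{capacity}.
\end{lemma}

\paragraph{Parsing.}
We use randomized recompression~\cite{MSU97,Jez16}. At level $0$ all boundaries of $X$ are present. The substrings between consecutive level-$t$ boundaries are the level-$t$ \emph{nodes}. An inner level-$t$ boundary between nodes $u$ and $v$, regarded as strings, has \emph{type} $(t,u,v)$. Round $t$ turns level $t-1$ into level $t$. If $t$ is odd, it removes the boundaries with $u=v$. If $t$ is even, it removes those with $\beta_t(u)=0$ and $\beta_t(v)=1$, where $\beta_t$ is a fresh random function from strings to bits. Thus each new node is a power $u^e$ or a pair $uv$ of old nodes.

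Suppose a string $U$ occurs in two strings that are parsed with the same $\beta_t$. A level-$t$ boundary in one occurrence is \emph{regular} if its two adjacent nodes lie inside the occurrence and are also level-$t$ nodes at the corresponding place of the other occurrence. The following is proved in Appendix~\ref{app:parse}.

\begin{lemma}\label{lem:parse}
\begin{enumerate}
\item Between two level-$t$ boundaries, the first $t$ levels of the parse agree with the parse of that substring on its own.
\item Each occurrence of $U$, ends included, has at most $2t+2$ level-$t$ boundaries that are not regular.
\item There is $L=\Theta(\log K)$ such that each fixed nonempty tame string is a single node at level $L$ with probability $1-\delta$.
\end{enumerate}
\end{lemma}

\section{Sketching the Script}\label{sec:script}

Our main result is the following.

\begin{theorem}\label{thm:script}
For $4\le k\le n$ there is a sketch of $k\,\sub{k}\log n+O(k\log n\log\log n)$ bits, with polynomial encoding and decoding time, such that for all $x,y\in\{0,1\}^n$ the following holds with probability at least $0.9$. The referee outputs the script of $(x,y)$ if $ed(x,y)\le k$, and ``error'' otherwise.
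\end{theorem}

\subsection{The Algorithm and Analysis}

We rely on two lemmas about tame strings. The first gives a hash function, which we call a \emph{gate}. It is proved in Section~\ref{sec:gate}.

\begin{lemma}\label{lem:gate}
There is $s=\sub{K}$ such that for every $\theta\in[1,K]$ there is a random polynomial-time function $\Gamma_\theta$ with the following property. For all tame $X,Y$ with $d=ed(X,Y)\le K$,
\[
\Pr[\Gamma_\theta(X)\ne\Gamma_\theta(Y)]\le sd/\theta
\qquad\text{and}\qquad
\Pr[\Gamma_\theta(X)=\Gamma_\theta(Y)]\le\delta^{\min\{1,d/\theta\}}.
\]
\end{lemma}

Set $k'=1000sk$ and $b=\lceil2^{\sqrt{\log K\log\log K}}\rceil$, and let $h$ be the least integer with $b^h>k'$. Since $s$ and $b$ are $K^{o(1)}$ and $c_0$ is large, we have $b^h\le K$ and $h=O(\sqrt{\log K/\log\log K})$. The second lemma gives a sketch for one tame string that changes little under few edits. It is proved in Section~\ref{sec:rec}.

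\begin{lemma}\label{lem:rec}
For each $j\in\{0,\dots,h\}$ there are $\Lambda_j\le sb(\log K)^{O(j)}$ and a random polynomial-time map $S_j$ from tame strings to arrays of $\Lambda_jb^j$ cells, each of $2^{O(j)}\log n$ bits. For all nonempty tame substrings $X,Y$ of the inputs with $d=ed(X,Y)\le K$:
\begin{enumerate}
\item[(a)] the expected number of cells in which $S_j(X)$ and $S_j(Y)$ differ is at most $\Lambda_jd$;
\item[(b)] if $d<b^j$, then with probability $1-\delta$ the script of $(X,Y)$ can be computed from the differing cells in polynomial time.
\end{enumerate}
\end{lemma}

\paragraph{The Blocks.}
For every time $t$ of the CGK walk we toss a public coin that shows heads with probability $c/P^2$, for a small constant $c>0$. Alice cuts $x$ just before position $i>1$ if $i$ is a break and the coin of the time at which her pointer first reaches $i$ shows heads. Bob does the same. We call the resulting pieces $x_1,x_2,\dots$ and $y_1,y_2,\dots$ \emph{blocks}.

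\begin{lemma}\label{lem:blocks}
If $ed(x,y)\le K$, then with probability $0.99$ the cuts are compatible, and $x_i$ and $y_i$ are tame whenever $x_i\ne y_i$.
\end{lemma}

\begin{proof}
Let $\A$ be the canonical alignment, and fix a walk satisfying Lemma~\ref{lem:cgk}. Call $t$ a \emph{mismatch} if $x'[t]\ne y'[t]$. Call a position of $x$ or $y$ \emph{risky} if it is within $4P$ of an end of the string, of an edit of $\A$, or of the pointer's position at a mismatch. There are $O(P^2)$ risky positions, so with probability $0.999$ none of their coins shows heads.

Suppose then that Alice cuts before $i$, and that her pointer reaches $i$ at time $t$. There is no mismatch while her pointer is in $[i-1..i+2P]$, so the two pointers move together during this time. Hence Bob's pointer first reaches some position $j$ at time $t$, and $x[i..i+2P]$ occurs in the padded $y$ at $j$. The pointers drift apart only at mismatches, so $|i-j|\le c_1K^2$. Also, $\A$ matches $x[i..i+2P]$ to an occurrence in $y$ at some $j'$ with $|i-j'|\le K$. If $j\ne j'$, this string has period $|j-j'|\le P$, although $i$ is a break. So $j=j'$ is a break of $y$, Bob cuts before it, and the pair of cuts lies on $\A$. By symmetry the cuts are compatible.

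Distinct positions use distinct coins. For each edit, each string and each direction, the nearest $\lfloor A/3\rfloor$ breaks, if they exist, produce a cut except with probability $\exp(-\Omega(P))$. A union bound shows that all blocks containing an edit are tame.
\end{proof}

\paragraph{The Sketch.}
We first set up the positions. Take a complete binary tree of depth $H=\lceil\log n\rceil$ whose $i$-th leaf holds the $i$-th block, or the empty string if there is none. Let $\len(u)$ be the total length below a node $u$. Let $T=1000k'(H+1)$, choose a public uniform $\xi\in\{0,\dots,T-1\}$, and write
\[
\len(u)+\xi=T\cdot\hi(u)+\lo(u),\qquad 0\le\lo(u)<T.
\]
Let $\Left(i)$ be the set of left siblings of the nodes on the path to leaf $i$, and let $\Hi(i)=\sum_{u\in\Left(i)}\hi(u)$. The number of characters before block $i$ is
\begin{equation}\label{eq:offset}
T\cdot\Hi(i)+\sum_{u\in\Left(i)}(\lo(u)-\xi).
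\end{equation}
Alice's sketch has four parts, and Bob's is built in the same way.
\begin{enumerate}
\item \emph{The first test.} Sample each time $t$ with probability $20/K$, and send a random $10$-bit hash of the sampled characters of $x'$.
\item \emph{The second test.} Apply an independent copy of $\Gamma_{k'}$ to each tame block, one copy per index, and give the other blocks a fixed label. Send a random $10$-bit hash of the list of labels.
\item \emph{The table.} For each block $x_i$, form the item $(i,\fp(x_i),\Hi(i))$. If $x_i$ is tame, also form an item $(i,a,\text{cell $a$ of }S_h(x_i))$ for each cell $a$. Send the table of these items with capacity $2000(\Lambda_h+1)k'$.
\item \emph{The low parts.} Fix a prime $q\in[T,2T]$. For each inner node $v$, let $V_v\in\mathbb F_q$ be a random function of $v$ and the list of blocks below it. Form the triple $(V_v,V_v^2,V_v\,\lo(u))$, where $u$ is the left child of $v$. Multiply the vector of all triples by a random matrix over $\mathbb F_q$ with $3kH+1$ rows, and send the result.
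\end{enumerate}
The referee reports ``error'' if the hashes of either test differ. Otherwise he decodes the table, which gives the indices of the differing blocks, and obtains their scripts from Lemma~\ref{lem:rec}. If there are more than $k$ edits in total, he reports ``error''. If not, he locates the differing blocks as described below and outputs the combined script.

\paragraph{Correctness.}
Let $d=ed(x,y)$. If $d>K$, then $ham(x',y')>K/2$ by Lemma~\ref{lem:cgk}, so the first test rejects with probability $0.99$. Assume now $d\le K$, fix blocks as in Lemma~\ref{lem:blocks}, and let $d_i=ed(x_i,y_i)$, so that $\sum_id_i=d$. If $d\ge k'$, then $\sum_i\min\{1,d_i/k'\}\ge1$. So the lists of labels agree with probability at most $\delta$, and the second test rejects with probability $0.99$. If $d\le k$, the two tests reject with probability at most $0.001+20c_1k^2/K+sk/k'\le0.003$.

It remains to analyze the decoding when $d<k'$. The differences $|\len_x(u)-\len_y(u)|$ sum to at most $(H+1)k'$ over all nodes. Hence with probability $0.999$ the two parties have the same value $\hi(u)$ at \emph{every} node, and so the same $\Hi(i)$ for every $i$. The items of equal blocks then cancel. By Lemma~\ref{lem:rec}(a), at most $2(\Lambda_h+1)k'$ items remain in expectation. By Markov's inequality the table is decoded with probability $0.998$. Lemma~\ref{lem:rec}(b) then gives all the block scripts with probability $1-K\delta$. In particular the referee learns $d$.

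Suppose $d\le k$. The two vectors of triples differ only at the at most $kH$ ancestors of differing blocks, which the referee knows. With probability $0.999$ the corresponding columns of the matrix are independent, so he recovers the difference of the vectors. With probability $0.999$ each of these ancestors $v$ has $V\ne V'$, where $V$ and $V'$ are Alice's and Bob's values of $V_v$. From $V-V'$ and $V^2-V'^2$ he gets $V$ and $V'$. The third coordinate of the difference is
\[
(V-V')\,\lo_x(u)-V'(\lo_y(u)-\lo_x(u)).
\]
Here $\lo_y(u)-\lo_x(u)=\len_y(u)-\len_x(u)$ is known from the block scripts. So he gets $\lo_x(u)$, and (\ref{eq:offset}) gives the position of every differing block. In every case the failure probabilities sum to less than $0.1$.

\paragraph{Complexities.}
The table has $O(\Lambda_hk'\log K)$ cells of $2^{O(h)}\log n$ bits. Since $s$, $b$ and $(\log K)^{O(h)}$ are all $\sub{k}$, this is $k\,\sub{k}\log n$ bits. The low parts take $O(kH\log q)=O(k\log n\,(\log k+\log\log n))$ bits. Every step takes polynomial time. This proves Theorem~\ref{thm:script}, given the two lemmas.

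\subsection{Proof of Lemma~\ref{lem:rec}}\label{sec:rec}

\paragraph{Proof Idea.}
We cut the string into segments with small grammars. A pair of segments with fewer than $b^{j-1}$ edits is handled by $S_{j-1}$. Any other pair gets different gate labels, and this reveals both grammars. A bad cut may destroy a whole table, but its probability is small in proportion to the size of the table.

\paragraph{The Full Proof.}
We use induction on $j$. The array $S_0$ is empty, $\Lambda_0=0$, and its decoder returns the empty script. Let $j\ge1$ and $\theta=b^j$. The case $d=0$ is trivial, so let $d\ge1$. The array $S_j$ consists of $R=O(\log K)$ independent trials. We describe one trial.

Parse $X$ for $L$ rounds with fresh functions $\beta_t$. \emph{Mark} each type $(t,u,v)$ with $t<L$ independently with probability $\gamma=1/(160\theta L^2)$. Cut $X$ at every boundary that has a marked type at some level. This gives the \emph{segments} $X_1,X_2,\dots$, and likewise $Y_1,Y_2,\dots$. Let $d_i=ed(X_i,Y_i)$.

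Parse each segment on its own with the same $\beta_t$. Its \emph{grammar} has a rule $(\fp(uv),\fp(u),\fp(v))$ or $(\fp(u^e),\fp(u),e)$ for each node formed by a merge. It also has one rule for each level-$L$ node, giving its fingerprint and its rank among those nodes. If there are more than $2L+1$ level-$L$ nodes, we let the grammar be empty. A nonempty grammar determines the segment.

\begin{claim}\label{cla:event}
With probability at least $1-d/(10\theta)$ over the parse and the marks, the following hold. Both $X$ and $Y$ are single nodes at level $L$. The cuts are compatible. For each $i$ with $d_i>0$, the grammars of $X_i$ and $Y_i$ are nonempty, have $O(\theta L^3)$ rules, and differ in $O(d_iL^2)$ rules.
\end{claim}

\begin{proof}
The first statement fails with probability at most $2\delta$. The canonical alignment has $d+1$ maximal matched fragments, some possibly empty. Apply Lemma~\ref{lem:parse}(2) to each. Over all levels below $L$ and both strings, at most $8dL^2$ boundaries are not regular. With probability $1-d/(20\theta)$ none of them has a marked type. A regular boundary has the same type as its partner under the alignment, so the cuts are then compatible.

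Let $\tau=\lceil\gamma^{-1}\ln(K/\delta)\rceil=O(\theta L^3)$. Starting from an edit, scan the boundaries of one string in one direction and list their types. One of the first $\tau$ distinct types is marked, except with probability $\delta/K$. So with probability $1-4\delta$, each segment containing an edit has at most $2\tau+L$ distinct types at its inner boundaries, in the parse of the whole string.

Now apply Lemma~\ref{lem:parse}(2) to such a segment and its occurrence in the whole string. In the segment's own parse, all but $O(L)$ nodes per level are the left parts of these types. At level $L$ no boundary is regular, so there are at most $2L+1$ nodes. By Lemma~\ref{lem:parse}(1), a node's rule is determined by its level and its string. Hence the grammar has $O(\theta L^3)$ rules. Finally, apply Lemma~\ref{lem:parse}(2) to the matched fragments of $X_i$ and $Y_i$. All but $O(d_iL^2)$ nodes are common to their parses, which bounds the number of differing rules. The total failure probability is at most $d/(20\theta)+6\delta\le d/(10\theta)$.
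\end{proof}

We next add information that locates the segments. The \emph{group} of a node of $X$ with end boundaries $a<a'$ is the set of segments whose left boundary lies in $[a,a')$. We ignore empty groups. A level-$t$ group is an interval of segments, and is a union of level-$(t-1)$ \emph{subgroups}. Its \emph{record} consists of:
\begin{itemize}
\item its level, its first index, its number of segments and their total length;
\item the number of segments and the total length of its first subgroup, if $t\ge1$;
\item the fingerprint of the concatenation of its segments.
\end{itemize}

\begin{claim}\label{cla:records}
In the event of Claim~\ref{cla:event}, the sets of records of $X$ and $Y$ differ in $O(dL^2)$ records. The records of $X$ that are not records of $Y$ determine every $i$ with $d_i>0$ and the position of $X_i$ in $X$.
\end{claim}

\begin{proof}
A node whose left boundary is regular is matched to a node of the other string. The two nodes have the same inner parse, and their groups and subgroups have the same indices. So their records agree unless the group contains a differing segment. This leaves $O(dL^2)$ records.

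Conversely, let a group of $X$ contain a differing segment. The concatenation of its segments differs from that of the corresponding segments of $Y$, because the cuts lie on an optimal alignment. So its record is not a record of $Y$. The level-$0$ groups are single segments, so their records identify the differing indices $i$. For each such $i$ we obtain the record of the group containing $X_i$ at every level.

The level-$L$ group contains all segments. It therefore suffices to compute, for a known subgroup of a known group, the total length of the preceding subgroups. This is $0$ for the first subgroup, and the difference of the two total lengths for the last one. Any other subgroup belongs to a node $u^e$. By Lemma~\ref{lem:parse}(1), copies $2,\dots,e$ of $u$ have cuts at the same relative places, their left ends included. So all subgroups except the first and the last have the same number of segments and the same total length. The indices tell us how many of them precede the given subgroup, and the group's record gives the length of the first subgroup.
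\end{proof}

Take fresh copies of $S_{j-1}$ and $\Gamma_{\theta/b}$. Let $\Gamma(X_i)$ be a random $\lceil\log(1/\delta)\rceil$-bit hash of $\Gamma_{\theta/b}(X_i)$. The \emph{items} of $X$ are:
\begin{enumerate}
\item its records;
\item $(i,\Gamma(X_i),\varrho)$ for each segment $X_i$ and each rule $\varrho$ of its grammar;
\item $(i,a,\text{cell $a$ of }S_{j-1}(X_i))$ for each segment $X_i$ and each cell $a$.
\end{enumerate}
Fix a parse and marks in the event of Claim~\ref{cla:event}. Equal segments have the same items of the last two kinds. So the expected number of differing items is at most
\[
O(dL^2)+\sum_i\Big(O(d_iL^2)+\frac{sd_i}{\theta/b}\cdot O(\theta L^3)+2\Lambda_{j-1}d_i\Big)\le\lambda d,
\qquad\text{where }\lambda=2\Lambda_{j-1}+O(sbL^3).
\]
The output of the trial is the table of the items with capacity $N=10\lambda\theta$. We set $\Lambda_j=20Rr\lambda$, so the $R$ tables have $\Lambda_j\theta$ cells in all. This recurrence gives $\Lambda_j\le sb(\log K)^{O(j)}$, and in particular $N\le\poly(K)$. The cell size grows by a constant factor per level.

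For (a), the expected number of differing cells in one trial is at most $r\lambda d+2rN\cdot d/(10\theta)=3r\lambda d$. The second term accounts for the failure of Claim~\ref{cla:event}.

For (b), let $d<\theta$. With probability at least $0.8$, Claim~\ref{cla:event} holds and at most $N$ items differ. The decoder then recovers the differing items with probability $1-\delta$, and Claim~\ref{cla:records} gives the differing segments and their positions. Consider a differing index $i$. If its items of the second kind show two different labels, then the decoder has both grammars in full. It expands them and computes the script by dynamic programming. Otherwise it runs the decoder of $S_{j-1}$ on the items of the third kind.

If $d_i\ge\theta/b$, the labels differ with probability $1-2\delta$. If $d_i<\theta/b$, the decoder of $S_{j-1}$ is correct with probability $1-\delta$. So a trial returns the script of $(X,Y)$ with probability at least $3/4$, and the majority of $R$ trials does so with probability $1-\delta$. We stop any trial that exceeds its polynomial time bound. \qed

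\subsection{Proof of Lemma~\ref{lem:gate}}\label{sec:gate}

\paragraph{Proof Idea.}
We divide the string into tiles, only $\poly(K)$ of which are not periodic. We give these tiles slots in a short string, and stretch or shrink the periodic parts between them to fit. Tiles that get different slots in $X$ and $Y$ are cheap to repair, and after the repair the shortening preserves the distance exactly.

\paragraph{The Full Proof.}
Assume $d\ge1$, and let $\A$ be the canonical alignment. A string for which the construction below is undefined gets a fixed label.

\smallskip\noindent\emph{Tiles.}
Let $m=30AG/\delta$. Choose a uniform residue modulo $m$, and call the integers with this residue \emph{grid points}. They cut a string into \emph{tiles} numbered $0,1,\dots$. With probability $1-\delta$, no grid point is within $3G$ of a break of $X$ or $Y$, of an edit of $\A$, or of an end of $X$. Fix such a grid. Then $X$ and $Y$ are cut at the same grid points. Around each of them, the nearest $4G$ characters of either string have a period at most $P$ and contain no edit of $\A$.

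\smallskip\noindent\emph{Masses.}
The first and last tiles have \emph{mass} $K+1$. For any other tile $W$, let $\rho$ be the shortest prefix such that the first $G$ characters of $W$ are a prefix of $\rho^\infty$. The mass of $W$ is its edit distance to the nearest prefix of $\rho^\infty$, capped at $K+1$. Write $\mu_X(g)$ for the mass of tile $g$ of $X$, and call a tile \emph{busy} if its mass is positive. An inner tile with no break has mass $0$, so at most $A+2$ tiles are busy.

Suppose $W$ has mass at most $K$, and let $C$ be a nearest prefix. An optimal alignment of $W$ and $C$ matches $2P$ consecutive characters among the last $G/2$ of $W$. From there on the two strings continue in the same periodic way. So we can choose $C$ to end with the same $2P$ characters as $W$, at no extra cost. We call replacing $W$ by this $C$ \emph{repairing} the tile. It makes the string periodic from $G$ characters before the tile to $G$ characters after it.

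Moving an end of a tile by at most $K$ characters does not change its mass. At the left end, a common first character of $W$ and $C$ can be added or cancelled. At the right end the same is true of a common last character, by the choice of $C$. Now $\A$ maps each tile of $X$ onto the corresponding tile of $Y$ with its ends so moved. Hence
\begin{equation}\label{eq:mass}
\sum_g|\mu_X(g)-\mu_Y(g)|\le d.
\end{equation}

\noindent\emph{Slots.}
Tile $g$ holds the \emph{tokens} $(g,1),\dots,(g,\mu_X(g))$, so there are $\poly(K)$ tokens. Choose a public uniformly random order of all possible tokens. Build a binary search tree on the busy tiles, as in~\cite{SA96}: the root is the tile holding the earliest token, and the tiles on its two sides are treated recursively. Thus $g'$ is an ancestor of $g$ exactly when it holds the earliest token of the tiles from $g$ to $g'$ inclusive. Let $\pi(g)$ be the left--right path from the root to $g$, and let
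\[
Z(X)=\{(g,a,\pi(g)):(g,a)\text{ is a token of }X\},\qquad\nu=|Z(X)\triangle Z(Y)|.
\]

\begin{claim}\label{cla:tree}
$\E[\nu]=O(d\log K)$. Also, there is $D=O(\log K)$ such that each of the two trees has depth at most $D$ with probability $1-\delta$.
\end{claim}

\begin{proof}
By (\ref{eq:mass}), we can pass from $\mu_X$ to $\mu_Y$ by adding or removing at most $d$ tokens, one at a time. Consider one such token, in tile $g_0$. Unless it is the earliest token of the tiles from $g_0$ to $g$ inclusive, it changes neither the ancestors of $g$ nor their order, so $\pi(g)$ stays the same. Thus $\pi(g)$ changes with probability at most $1/w(g)$, where $w(g)$ is the number of tokens in those tiles. On each side of $g_0$, the sum of $\mu(g)/w(g)$ over the current masses $\mu$ is at most a harmonic sum, which is $O(\log K)$. This proves the first statement.

Scan the tokens from a tile $g$ to the left and to the right. Each ancestor of $g$ gives a new minimum in one of the two scans. The number $M$ of new minima among $w$ randomly ordered tokens satisfies $\E[2^M]=\prod_{i\le w}(1+1/i)=w+1$. Markov's inequality and a union bound give the second statement.
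\end{proof}

Assume that both depths are at most $D$. The \emph{slot} $\sigma(g)<2^{D+1}$ of a busy tile is the in-order number of the node $\pi(g)$ in the complete binary tree of depth $D$. It increases with $g$.

\smallskip\noindent\emph{Shortening.}
Put $\Delta(g)=(2\sigma(g)-g)m$. Let $g<g'$ be consecutive busy tiles. The tiles between them, together with the adjacent $G$ characters of $g$ and of $g'$, form a stretch with shortest period $p\le P$. Add or remove whole periods to change its length by
\begin{equation}\label{eq:change}
p\big(\lfloor\Delta(g')/p\rfloor-\lfloor\Delta(g)/p\rfloor\big).
\end{equation}
The part strictly between the two tiles then has length within $P$ of $(2(\sigma(g')-\sigma(g))-1)m$, which is positive. Doing this for all consecutive busy tiles gives a string $\hat X$ of length at most $\ell=2^{D+3}m=\poly(K)$.

\begin{claim}\label{cla:short}
If $\nu\le K$, then $|ed(\hat X,\hat Y)-d|\le2\nu$.
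\end{claim}

\begin{proof}
Call a tile \emph{stable} if it is busy in both strings and has the same slot in both. All tokens of the other tiles contribute to $\nu$, so those tiles have total mass at most $\nu\le K$. In particular the first and last tiles are stable. Repair all busy tiles that are not stable, in all four strings $X,Y,\hat X,\hat Y$. This changes each of $ed(X,Y)$ and $ed(\hat X,\hat Y)$ by at most $\nu$. We show that the two repaired pairs have the same distance.

Between two consecutive stable tiles, each repaired string is periodic. The shortest period $p$ is the same in all four, since $\A$ has no edits near grid points. The changes (\ref{eq:change}) across this stretch telescope, so their sum is the same for $X$ and for $Y$. We can therefore pass from one repaired pair to the other in steps, each of which adds or removes one period in corresponding stretches of both strings. At all times these stretches have length at least $2G$, and their starting positions differ by at most $\nu$.

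Suppose that the pair on one side of a step has distance at most $2K$. An optimal alignment has at most $2K$ edits and shifts by at most $2K$. So it matches $p$ consecutive characters that lie inside the stretch in both strings. Duplicating or deleting these characters gives an alignment of the same cost for the pair on the other side. Applying this in both directions shows that the step preserves the distance. The first repaired pair has distance at most $d+\nu\le2K$, so every step does.
\end{proof}

\noindent\emph{The gate.}
Pad $\hat X$ with zeros to a string $\bar X$ of length $\ell$. With $\varphi$ from Lemma~\ref{lem:or}, define
\[
\Psi(X)=\big(\varphi(\bar X),\ |\hat X|,\ 2\cdot\mathbf 1_{Z(X)}\big),\qquad\psi=\|\Psi(X)-\Psi(Y)\|_1.
\]
With probability $1-4\delta$, the grid, both depths and $\varphi$ are as required. Let $s_0=\sub{K}$ be the distortion of $\varphi$, and let $\hat d=ed(\hat X,\hat Y)$. Padding changes the distance by at most $\big||\hat X|-|\hat Y|\big|\le\hat d$. Hence
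\[
\hat d+2\nu\le\psi\le(2s_0+1)\hat d+2\nu.
\]
If $\nu\le K$, Claim~\ref{cla:short} gives $d\le\psi\le O(s_0)(d+\nu)$. If $\nu>K$, then $\psi\ge d$ and $\nu/\theta>1$. In both cases $\psi\ge d$ and $\min\{1,\psi/\theta\}\le O(s_0)(d+\nu)/\theta$.

Partition the space into cubes of side $\theta$, with an independent uniform shift in each coordinate. Label $X$ by the cube containing $\Psi(X)$. Given $\Psi$, the two labels differ with probability between $1-\exp(-\psi/\theta)$ and $\min\{1,\psi/\theta\}$. By Claim~\ref{cla:tree}, the overall probability that they differ is therefore at most $O(s_0\log K)\,d/\theta+4\delta=O(s_0\log K)\,d/\theta$. It is at least $(1-4\delta)(1-\exp(-d/\theta))\ge\frac12\min\{1,d/\theta\}$. Let $\Gamma_\theta$ be the list of $\lceil2\ln(1/\delta)\rceil$ independent labels. Both bounds of the lemma follow, with $s=O(s_0\log^2K)$. \qed

\section{Sketching the Distance}

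Without positions, we can remove all dependence on $n$.

\begin{theorem}\label{thm:distance}
For $4\le k\le n$ there is a sketch of $k\,\sub{k}$ bits, with polynomial encoding and decoding time, such that for all $x,y\in\{0,1\}^n$ the following holds with probability at least $0.9$. The referee outputs $ed(x,y)$ if it is at most $k$, and ``error'' otherwise.
\end{theorem}

\subsection{The Algorithm}

We modify the sketch of Section~\ref{sec:script}, and all decoders now return distances. Let $c$ be a large constant and let $e_0=100AG$.
\begin{enumerate}
\item We drop the low parts and the values $\Hi(i)$. In place of the records we keep only the items $(i,\fp(X_i))$.
\item In each table, we replace the indices of blocks or segments, and all fingerprints, by fresh random hashes of $c\log K$ bits.
\item In each rule we replace an exponent $e$ by $\min\{e,e_0\}$. We also add to the rule of a node $u$ the number $\alpha|u|\bmod1$, rounded to $c\log K$ bits. Here $\alpha\in[0,1)$ is uniform and fresh for each trial.
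\end{enumerate}
The items may now form a multiset. The table of Appendix~\ref{app:table} is a sum over items, so common items still cancel, and Lemma~\ref{lem:rec}(a) still holds. When Claim~\ref{cla:event} holds, the differing segments involve only $\poly(K)$ indices and distinct nodes, so their hashes are distinct with probability $1-\delta$. The same holds for the differing blocks. The cells of $S_j$ now have $2^{O(j)}\log K$ bits, which gives the stated size.

\subsection{The Analysis}

Only one step of the earlier analysis changes: the decoder can no longer expand a revealed grammar exactly. The next lemma replaces that step and completes the proof of Theorem~\ref{thm:distance}.

\begin{lemma}
Let $X,Y$ be tame with $ed(X,Y)\le K$. From their modified grammars, if these are nonempty and have no hash collisions, one can compute $ed(X,Y)$ with probability $1-\delta$ over $\alpha$.
\end{lemma}

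\begin{proof}
A power $u^e$ with $e>e_0$ in a tame string has no break of its own, since the shifts of one break would give more than $A$ breaks. So its shortest period is at most $P$ and divides $|u|$. Expanding the modified grammar therefore gives the true string with whole periods deleted from some periodic stretches, each of which keeps at least $e_0$ characters. The decoder sees all breaks, in order and with their surroundings.

Call the breaks and the ends of both strings \emph{landmarks}. A landmark inside a power with $e>e_0$ is within $2P$ of an end of that power. So, by descending the parse, the decoder can write the true position of each landmark as a known integer plus a combination of $O(L)$ node lengths, with known coefficients at most $e_0$. This gives $\alpha$ times the position, modulo $1$, up to an error $\poly(K)K^{-c}$. For an integer $z\ne0$, the number $\alpha z\bmod1$ is uniform. Hence with probability $1-\delta$ the decoder determines, for every two landmarks, whether their positions differ by at most $4G$, and if so by how much.

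Link such landmarks, and call the connected components \emph{clusters}. A cluster spans fewer than $e_0/2$ positions, so nothing was deleted between two of its landmarks. A cluster is \emph{mixed} if it has landmarks of both strings, and \emph{one-sided} otherwise. The first and last clusters are mixed. A \emph{gap} is the region between two consecutive mixed clusters.

Fix an optimal alignment. On each side of a cluster that faces another cluster, at distance between $G/2$ and $G$, it matches $2P$ consecutive characters. Opposite a one-sided cluster, the other string is periodic. It follows that within one gap, all the stretches between clusters, in both strings, are substrings of $\rho^\infty$ for a single primitive $\rho$.

The decoder knows the order of the clusters in each string. It may not know how the one-sided clusters of $X$ and of $Y$ interleave in a gap, so it puts those of $X$ first. It adds copies of $\rho$ to the expanded strings until the clusters are in this order and more than $4G$ apart, and the landmarks of each mixed cluster have their true relative positions. This is possible because the expanded lengths across a gap agree with the true lengths modulo $|\rho|$. Call the result $(X^*,Y^*)$. The decoder outputs $ed(X^*,Y^*)$.

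We show that $ed(X^*,Y^*)\le ed(X,Y)$. Cut the optimal alignment inside each of the matched pieces above, at a point where both strings start a copy of $\rho$. The part around a one-sided cluster aligns a substring of one string with a power of $\rho$. A part between two clusters aligns two powers of $\rho$, and so costs at least the difference of their lengths.

To align $X^*$ with $Y^*$, reuse the part around every cluster, in the new order, and match copies of $\rho$ in between. The shift stays at most $K$, so the parts do not overlap. At the end of each gap, make up the remaining length difference by insertions or deletions. The mixed clusters are laid out as before, so this difference equals the sum of the signed length differences of the old parts between clusters in that gap. Hence the cost does not increase. Now $ed(X^*,Y^*)\le K$, and the same argument with the pairs exchanged gives equality.
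\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that the overhead of an edit distance sketch can be made subpolynomial in the threshold rather than in the length. The natural final goal is $O(k\log(n/k))$ bits for the script. We have neither achieved it nor ruled it out, and even $k\,\poly(\log n)$ bits for all $k$ remains open.

Two factors separate us from that goal. The first is $\sub{k}$, and a better gate cannot remove it. Strings of length at most $K$ are tame, and on them $\sum_\theta\theta\Pr[\Gamma_\theta(X)\ne\Gamma_\theta(Y)]$, summed over the powers of two $\theta\le K$, is an $\ell_1$ metric with distortion $O(s\log K)$. By the lower bound of~\cite{OAI26}, the value of $s$ in Lemma~\ref{lem:gate} is therefore optimal up to the constant in the exponent. This limits the method and is not a lower bound for sketches. The second factor is the $\log\log n$ in the cost of locating blocks, which matters only for very small $k$.

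Finally, our encoder takes polynomial time, whereas the encoder of~\cite{BZ16} also works in one pass. Can sketches of our size be computed in one pass, in space close to their size?

\appendix
\section{Missing Proofs in the Preliminaries}

\subsection{Proof of Lemma~\ref{lem:table}}\label{app:table}

Regard the items as integers in $[1..2^\ell]$. Let $r=\lceil\log(2N/\delta)\rceil$ and $Q=10rN2^\ell/\delta$, and let $\chi$ be a random function from items to $\mathbb Z_Q$. Each of $r$ rows hashes the items independently into $2N$ cells. A cell stores the sum of $(z,\chi(z))$ over its items $z$, modulo $Q$. Common items cancel, which gives the first property.

The decoder subtracts the tables. It reports $z$ with a sign whenever a cell of the difference equals $\pm(z,\chi(z))$ with that sign. Except with probability $N2^{-r}\le\delta/2$, every item of $Z\triangle Z'$ has a row in which it shares its cell with no other such item, and so it is reported. A false report needs a cell with at least two items of $Z\triangle Z'$. One of them differs from the reported item, and its value under $\chi$ is uniform. So a false report has probability at most $1/Q$ for each cell and sign, and at most $\delta/2$ in total. \qed

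\subsection{Proof of Lemma~\ref{lem:parse}}\label{app:parse}

Part 1 follows by induction on the level, since the fate of a boundary depends only on its two adjacent nodes.

For Part 2, we maintain a set $C_t$ of places in $U$ that are consecutive level-$t$ boundaries in both occurrences. We start with all boundaries of $U$. Every element of $C_t$ except the first and the last is regular, and so has the same fate in both strings. Let $C_{t+1}$ consist of those that survive. By induction, each occurrence has at most $2t$ level-$t$ boundaries outside $C_t$. Hence at most $2t+2$ are not regular.

For Part 3, note first that adjacent nodes differ after an odd round. If they were equal, then by Part 1 they would be powers of the same node of the previous level, and their common boundary would have been removed. So each remaining inner boundary is removed in the next round with probability $1/4$, given the past. Thus a fixed inner boundary survives $t$ rounds with probability at most $(3/4)^{\lfloor t/2\rfloor}$.

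A tame string is a concatenation of at most $A+2P$ single characters and at most $A+1$ pieces with periods at most $P$. Extend each piece to a two-sided infinite periodic word, and parse that word by the same rules, stopping if no boundary remains. The arguments above apply to it as well. Its boundaries are invariant under shifting by the period, so they fall into at most $P$ classes. For some $t=O(\log K)$, with probability $1-\delta/2$ no class of any piece survives $t$ rounds. By Part 2, the tame string then has at most $2t+2$ boundaries in each piece, and so $\poly(K)$ boundaries in all. Another $O(\log K)$ rounds remove all the inner ones with probability $1-\delta/2$. \qed

\end{document}
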